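\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sg}{\varsigma}
\DeclareMathOperator{\sgn}{sgn}

\title{Exponential scalar mixing by time-periodic two-dimensional flows of arbitrary finite smoothness}
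\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite $r$, we construct a deterministic, time-periodic, incompressible velocity field of class $C^r$ which mixes all passive scalars exponentially fast, on the two-torus and on every other closed oriented surface. We modify a pseudo-Anosov map so that the folds created by smoothing it are carried off along infinite chains of heteroclinic tangencies, and we conclude with the strong positive recurrence theory of Buzzi, Crovisier, and Sarig. We do not obtain the case $r=\infty$.
\end{abstract}

\section{Introduction}

Let $S$ be a closed, connected, oriented Riemannian surface, for instance the flat torus $\T^2$. We study a passive scalar carried by a deterministic, time-periodic, incompressible flow on $S$,
\begin{equation}\label{eq:transport}
\dot\varphi_t+V_t\cdot\nabla\varphi_t=0,\qquad \nabla\cdot V_t=0,\qquad V_{t+1}=V_t .
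\end{equation}
We show that such a flow can mix every scalar exponentially fast while having any prescribed number of derivatives.

\begin{theorem}[Exponential mixing by a periodic flow]\label{thm:main}
For every integer $r\ge2$ there are a divergence-free velocity field $V$ of class $C^r$ on $\R\times S$, with period one in time, and a constant $C>0$ such that every solution of \eqref{eq:transport} with $\varphi_0\in H^1(S)$ and $\int\varphi_0=0$ satisfies
\[
\|\varphi_t\|_{H^{-1}}\le Ce^{-t/C}\|\varphi_0\|_{H^1}\qquad\text{for all }t\ge0 .
\]
\end{theorem}

No Lipschitz field can mix faster than exponentially. Theorem~\ref{thm:main} follows from a statement about the time-one map.

\begin{theorem}[Decay of correlations]\label{thm:map}
The field $V$ can be chosen so that its time-one map $f$ is Bernoulli for the normalized area and
\[
\Big|\int\phi\,(\psi\circ f^n)-\int\phi\int\psi\Big|\le Ce^{-n/C}\|\phi\|_{C^1}\|\psi\|_{C^1}\qquad\text{for all }n\ge0 .
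\]
Moreover, the top Lyapunov exponents of all ergodic measures of $f$ have a common positive lower bound.
\end{theorem}

In particular, the sphere carries exponentially mixing area-preserving diffeomorphisms of every finite smoothness, and so does the identity isotopy class of the torus.

The result has two limitations. The field depends on $r$, and our rate degenerates as $r\to\infty$, so we do not obtain a $C^\infty$ example. The field is also designed for the purpose, and we make no claim about typical flows.

By the argument of \cite{BBPSb,CR}, the flow produces a cumulative Batchelor spectrum. Let $\Pi_{\le N}$ be the projection onto the eigenfunctions of $-\Delta$ with eigenvalue at most $N^2$.

\begin{corollary}[Cumulative Batchelor spectrum]\label{cor:batchelor}
Let $\vartheta\in H^1(S)$ be nonzero with mean zero, let $B_t$ be a Brownian motion, and let $\dot\varphi_t+V_t\cdot\nabla\varphi_t=\vartheta\,\dot B_t$ with $\varphi_0=0$. There is $C(\vartheta)>0$ such that, for all large $N$,
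\[
C^{-1}\log N\le\liminf_{t\to\infty}\E\|\Pi_{\le N}\varphi_t\|_{L^2}^2\le\limsup_{t\to\infty}\E\|\Pi_{\le N}\varphi_t\|_{L^2}^2\le C\log N .
\]
\end{corollary}

\subsection{Background}

Regular exponential mixers in two dimensions are usually obtained from randomness. This is done for stochastic flows in \cite{DKK} and for randomly shifted shears in \cite{BCG}. Bedrossian, Blumenthal, and Punshon-Smith \cite{BBPS} treat the stochastic Navier--Stokes equations. Cooperman and Rowan \cite{CR}, whose work is our starting point, show that finitely many forced modes suffice. All of these arguments use a fresh supply of noise at every time.

The deterministic flows of \cite{ACM,YZ} are adapted to the initial datum, and the time-periodic mixers of \cite{EZ} are not Lipschitz. The closest earlier results are those of Myers Hill, Sturman, and Wilson \cite{MSW} and of Elgindi, Liss, and Mattingly \cite{ELM}. They prove exponential mixing for periodically alternating piecewise linear shears; see \cite{LM} for the Batchelor spectrum of such a flow. These fields are Lipschitz but not $C^1$, and their corners are what keep the dynamics uniformly hyperbolic. The question of a smooth time-periodic mixer on $\T^2$ is raised in \cite{CRWZ}; see also the survey \cite{CCIM}. Periodically repeated random protocols are known to mix for exponentially long but finite times \cite{DFO}. In three dimensions, a smooth steady exponential mixer was recently constructed in \cite{JZ}.

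The difficulty is that the time-one map is isotopic to the identity and so cannot be Anosov. An area-preserving surface diffeomorphism which is not Anosov is a $C^1$ limit of maps with elliptic periodic points \cite{New}, and in high smoothness such points are typically surrounded by invariant circles. Katok \cite{Kat} constructed smooth Bernoulli maps on every surface by slowing down a hyperbolic map near its singularities. This creates neutral fixed points, which rule out an exponential rate. Polynomial rates for maps of this kind are proved in \cite{PSS,Vec}.

\subsection{Sketch of the main contributions}

We start from a pseudo-Anosov map which is isotopic to the identity. A singularity with three or more prongs is replaced by a row of hyperbolic saddles. A one-pronged singularity has index zero, and we replace it by a flow box. This creates a closed curve of \emph{folds}, along which the unstable direction turns through the stable one. Uncontrolled returns of folds to themselves are what produce elliptic islands.

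Our main contribution is a device, which we call a \emph{chain}, that takes an arc of folds and never releases it. It consists of infinitely many \emph{levels}. Each level sharpens the fold, releases the points which are no longer close to it, and passes a much thinner neighborhood of the arc to the next level. A chain cannot hold a whole closed curve. We therefore cover the curve by two overlapping arcs, and hold one in the future and the other in the past. Each chain supplies the condition that the other needs at the ends of its arc.

A level consists of twenty passages near heteroclinic tangencies, at a small distance $d$ from the separatrices. There a shear of size $d$ has an effect of size one. A level takes time $O(\log(1/d))$ and sharpens the fold by a small power of $d$. Thus $\log(1/d)$ grows geometrically from level to level, which is what gives an exponential rate. The sharpening uses shears that vary on a scale $d^{c/r}$, which is why the smoothness is finite.

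Several ingredients come from elsewhere. Slowing a pseudo-Anosov map along its local flow goes back to \cite{Kat,GK}, and we claim no novelty for splitting a multiple saddle into simple ones. Tangencies which do not destroy a cone field appear in \cite{Enr}. The amplification of small shears along a sequence of tangencies is the mechanism of \cite{GTS,BT}. We measure expansion with quadratic forms as in \cite{Woj}.

\section{Overview and notation}

\subsection{Setting and notation}

We write $c,C$ for positive constants which may change from line to line, and $A\asymp B$ for $cB\le A\le CB$. For an ergodic measure $\nu$, we write $h(\nu)$ for its entropy and $\lambda(\nu)$ for its top Lyapunov exponent. We use standard Pesin theory as in \cite{BP}.

A \emph{cone} in a plane is a closed proper interval of lines with nonempty interior. For cones $\cC'\subset\cC$, let $[\cC':\cC]$ be the infimum of those $\theta$ for which, in some projective coordinate, $\cC=[-1,1]$ and $\cC'\subset[-\theta,\theta]$. This is Birkhoff's contraction coefficient. It is submultiplicative, and it is unchanged when we pass to the complementary cones.

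Given an area form, each cone is $\{Q_\cC\ge0\}$ for a unique quadratic form $Q_\cC$ of determinant $-1$. If $M$ is linear and $[M\cC:\cC']\le\theta<1$, then diagonalizing the two forms gives
\begin{equation}\label{eq:Q}
Q_{\cC'}(Mv)\ge\theta^{-1}|\det M|\,Q_\cC(v)\qquad\text{for }v\in\cC .
\end{equation}

\subsection{Reduction to a block decomposition}

The following proposition collects what we need from the construction. It is proved in Sections~\ref{s:skeleton}--\ref{s:sep}.

\begin{proposition}[Block decomposition]\label{prop:blocks}
There is a periodic divergence-free $C^r$ field whose time-one map $f$ has the following properties. There are a finite set $O$ of hyperbolic fixed points and an invariant Borel set of \emph{regular} points, which carries every ergodic measure not supported on $O$. Each regular orbit is divided, measurably and equivariantly, into finite consecutive \emph{blocks}, and a cone $\cC(x)$ is given at the first point of each block. Write $T(x)$ for the length of the block containing $x$, and $T^*(x)$ for the total length of that block and its two neighbors.
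\begin{enumerate}
\item[(i)] There is $\chi>0$ such that a block of length $T$ starting at $x$ satisfies
\[[Df^T\cC(x):\cC(f^Tx)]\le e^{-2\chi T}.\]
The angle between $Df^T\cC(x)$ and the boundary of $\cC(f^Tx)$ is at least $e^{-CT}$.
\item[(ii)] For each neighborhood $U$ of $O$, a block has at most $C(U)\log(2T)$ points outside $U$.
\item[(iii)] Each block has a \emph{record}, and blocks of length $T$ have at most $\exp(C\log^2(2T))$ different records. For each large $T_0$ there is $\varrho>0$ with the following property. Suppose that $x,y$ are regular, their orbits stay $\varrho$-close, and their blocks of length greater than $T_0$ start at the same times and have the same records. If $T^*(f^nx)$ tends to infinity in neither time direction, then $x=y$.
\item[(iv)] There is a hyperbolic fixed point $p$ such that, for almost every $x$, the manifold $W^u(x)$ crosses $W^s(p)$ transversally and $W^s(x)$ crosses $W^u(p)$ transversally.
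\end{enumerate}
\end{proposition}

By (i), the cones define an invariant splitting $E^u\oplus E^s$ along regular orbits. At an endpoint of a block, $\sqrt{Q_\cC}$ agrees with the norm on $E^u$ up to a factor $e^{CT^*}$, and the angle between $E^u$ and $E^s$ is at least $e^{-CT^*}$. Let $\lambda_*$ be constant on each block, with sum over the block equal to the logarithmic growth of $\sqrt{Q_\cC}$ on $E^u$. Then $\lambda_*\ge\chi$ by \eqref{eq:Q}. Since $f$ preserves area, each of $\log\|Df^n(x)\|$, $\log\|Df^n|_{E^u(x)}\|$ and $-\log\|Df^n|_{E^s(x)}\|$ equals
\begin{equation}\label{eq:growth}
\sum_{j=0}^{n-1}\lambda_*(f^jx)+O\big(T^*(x)+T^*(f^nx)\big).
\end{equation}
By recurrence, $\lambda(\nu)=\int\lambda_*\,d\nu\ge\chi$ for every ergodic $\nu$ on the regular set.

A long block produces a definite amount of expansion and almost no entropy. The next lemma makes this precise.

\begin{lemma}[Long blocks cost pressure]\label{lem:tight}
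Let $\nu_k$ be ergodic measures on the regular set with $h(\nu_k)-\lambda(\nu_k)\to0$. Then $\lim_{T_0\to\infty}\limsup_k\nu_k(T>T_0)=0$.
\end{lemma}

\begin{proof}
Pass to any subsequence along which the law of $(T,T^*)$ converges on $(\N\cup\{\infty\})^2$, and let $\beta$ be the limiting mass of $\{T=\infty\}$. We must show that $\beta=0$. Short blocks adjacent to very long ones occupy a small fraction of the time, so $\beta$ is also the mass of $\{T^*=\infty\}$.

Let $\cQ$ be the partition which labels the first point of each block of length greater than $T_0$ by its length and record, and puts all other points in one atom. If $p_T$ is the measure of the set of first points of blocks of length $T$, then $\sum Tp_T\le1$. Using $p\log(1/p)\le2p\log T+T^{-2}$ and (iii), we see that the entropy of $\cQ$ tends to zero as $T_0\to\infty$, uniformly in the measure. Given $\eta>0$, fix $T_0$ so that this entropy is at most $\eta$ and $\lim_k\nu_k(T^*>T_0)\le\beta+\eta$.

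Fix $n$. As in the proof of Ruelle's inequality, take a very fine partition $\cP$ into cells of bounded eccentricity and comparable size, so that $f^n(\cP(x))$ meets at most $C\|Df^n(x)\|$ cells for every $x$. We arrange that each point of $O$ is interior to a cell. By (iii), the partition $\cP\vee\bigvee_{j<n}f^{-j}\cQ$ is a generator for $f^n$. Set
\[
G=\{x:\cP(f^nx)=\cP(x)\},\qquad E=\{T^*\le T_0,\ T^*\circ f^n\le T_0\}.
\]
Then
\[
n\,h(\nu_k)\le n\eta+H_{\nu_k}(f^{-n}\cP\mid\cP)\le n\eta+\log2+\int_{G^c}\log\big(C\|Df^n\|\big)\,d\nu_k .
\]
By (ii), all but a vanishing fraction of a very long block lies in $G$ and has its $n$th iterate in the same block. Hence $\limsup_k\nu_k(G^c\setminus E)\le2\eta$. On $E$ we use \eqref{eq:growth} and $\lambda_*\ge\chi$ to get
\[
\int_E\log\|Df^n\|\,d\nu_k\le C(T_0)+n\lambda(\nu_k)-n\chi\,\nu_k(E^c).
\]
Letting $k\to\infty$ gives $\chi\beta\le C\eta+C(T_0)/n$. We let $n\to\infty$ and then $\eta\to0$.
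\end{proof}

We use the following case of \cite[Theorem G]{BCS}: the potential is the geometric one, and the homoclinic class has period one because it contains a fixed point.

\begin{theorem}[Buzzi--Crovisier--Sarig]\label{thm:bcs}
Let $f$ be a $C^2$ diffeomorphism of a closed surface and let $X$ be the Borel homoclinic class of a hyperbolic fixed saddle. Let $P$ be the supremum of $h(\nu)-\int\log\|Df|_{E^u}\|\,d\nu$ over invariant measures on $X$. Suppose that there is $\chi'>0$ such that, for each $\eta>0$, there are $C$, $P_0<P$ and $c>0$ with the following property. Every ergodic $\nu$ on $X$ with $h(\nu)-\lambda(\nu)>P_0$ gives mass greater than $c$ to the set of $x$ for which
\begin{equation}\label{eq:pesin}
\max\big(\|Df^k|_{E^s(f^nx)}\|,\|Df^{-k}|_{E^u(f^nx)}\|\big)\le Ce^{-\chi'k+\eta|n|}\qquad(n\in\Z,\ k\ge0).
\end{equation}
Then exactly one invariant measure on $X$ attains $P$. It is Bernoulli and has exponential decay of correlations for H\"older observables.
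\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:map}]
By (iv), the area is carried by the Borel homoclinic class of $p$. By Ruelle's inequality and Pesin's formula, $P=0$ and the area attains it.

Let $\eta'>0$ be small. By Lemma~\ref{lem:tight}, there are $T_0$ and $P_0<0$ such that $h(\nu)-\lambda(\nu)>P_0$ implies $\nu(T>T_0)\le\eta'^2$. We take $P_0$ close enough to zero to exclude the measures on $O$. By the maximal ergodic theorem, on a set of $\nu$-measure greater than $1/2$ the frequency of $\{T>T_0\}$ in every time window $[-n,n]$ is at most $\eta'$. For such $x$ we have $T^*(f^nx)\le C(T_0+\eta'|n|)$. Then \eqref{eq:growth} gives \eqref{eq:pesin} with $\chi'=\chi/2$ and $\eta=C\eta'$, so Theorem~\ref{thm:bcs} applies. The bound on the exponents was noted after \eqref{eq:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Mollify $\varphi_0$ and a test function $\psi$ at scale $\varrho$. Theorem~\ref{thm:map} gives
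\[|\langle\varphi_n,\psi\rangle|\le C(\varrho+\varrho^{-2}e^{-n/C})\|\varphi_0\|_{H^1}\|\psi\|_{H^1},\]
and we optimize in $\varrho$. Between integer times the $H^{-1}$ norm changes by a bounded factor.
\end{proof}

\subsection{Cumulative Batchelor spectrum}

\begin{proof}[Proof of Corollary~\ref{cor:batchelor}]
Let $\Phi_{s,t}$ be the solution operator of \eqref{eq:transport}. The It\^o isometry gives
\[\E\|\Pi_{\le N}\varphi_t\|_{L^2}^2=\int_0^t\|\Pi_{\le N}\Phi_{s,t}\vartheta\|_{L^2}^2\,ds.\]
By Theorem~\ref{thm:main}, the integrand is at most $C\min(1,N^2e^{-(t-s)/C})$. Since $V$ is Lipschitz, it is at least $\|\vartheta\|_{L^2}^2-N^{-2}e^{C(t-s)}\|\vartheta\|_{H^1}^2$. Integrating gives both bounds.
\end{proof}

\section{A pseudo-Anosov map with heteroclinic tangencies}\label{s:skeleton}

We fix a large odd integer $K\ge100(r+2)$ and set
\[
\gamma=\frac1{2K},\qquad\mu=\frac\gamma{100},\qquad m=10^4 .
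\]
The small parameters $R_0,h_0,h_1,\ep_0,d_*$ introduced below are chosen in this order.

\subsection{The map and the sites}\label{ss:sites}

Take a triangulation of $S$ with at least $80$ faces. Draw a small circle around each vertex. Along each edge, draw a thin oval which crosses each of the two circles at its ends twice. The circles and the ovals are two multicurves which together cut $S$ into discs, and there is a hexagon inside each face.

Thurston's construction \cite[Section 6]{Thu} gives a flat metric on $S$, with a cone point of angle $j\pi$ in each $2j$-gon, in which the two multitwists are affine. The product $g$ of one multitwist with the inverse of the other is an affine pseudo-Anosov map. Here we allow one-pronged singularities. The map $g$ is isotopic to the identity, since all the curves bound discs, and it has at least $80$ singularities with three prongs.

We replace $g$ by a high power. Then it fixes every separatrix and a regular point $p$, and in flat coordinates it is $(u,s)\mapsto(e^Lu,e^{-L}s)$, where
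\[q:=e^{-L/m}\le m^{-4}.\]
Every half-leaf which does not end at a singularity is dense, also in the orientation double cover. It therefore crosses each transverse segment in both directions. The \emph{standard cone} is $\{|ds|\le|du|\}$.

Near a singularity, $g$ is the time-$L$ map of the flow $\dot u=u$, $\dot s=-s$, which preserves $H=us$. Along an unstable separatrix we use the coordinates $(\tau^u,H)$ with $\tau^u=\log|u|$. Along a stable one we use $(\tau^s,H)$ with $\tau^s=-\log|s|$. In both, the area is $d\tau\wedge dH$ and $g$ translates $\tau$ by $L$. Where an unstable and a stable separatrix cross, the change from the first chart to the second has derivative $\big(\begin{smallmatrix}0&-1/c_z\\c_z&0\end{smallmatrix}\big)$. The sign of $c_z$ is the sign of the crossing.

For $i\in\Z/40\Z$, let $\sg_i=1$ if $-10\le i\le9$ and $\sg_i=-1$ if $10\le i\le29$. Choose distinct three-pronged singularities $o_i$ and a stable separatrix $W_i^s$ of each. Let $W^u_i$ be the unstable separatrix next to $W^s_i$ on the side $\sg_iH<0$. Choose a crossing
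\[
z_i\in W^u_{i-1}\cap W_i^s\quad\text{of sign }\sg_i .
\]
For each one-pronged singularity, choose a positive crossing of its unstable separatrix with $W_0^s$ whose coordinate $\tau^s$ is within $m^{-3}$ of that of $z_0$. We call this crossing a \emph{feeder}. The $z_i$ and the feeders are the \emph{sites}.

We make the same choices for $g^{-1}$, using $40$ other singularities. Every modification described below for $g$ is also made for $g^{-1}$. The two sets of modifications have disjoint supports, and we describe only the first.

Let $Z$ be the compact set formed by the singularities and the orbits of all sites. Let $\cN$ be a neighborhood of $Z$ made of finitely many disjoint closed discs: a small one around each singularity, and a much smaller one around each remaining point of $Z$, including each site. Let $\cN'$ be a closed neighborhood of $Z$ inside the interior of $\cN$, and let $l_0$ be its distance from the complement of $\cN$.

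By density and compactness, a compact segment $\Sigma\ni p$ of the stable leaf of $p$ crosses every curve of length $l_0$ which is tangent to the standard cone and avoids the interior of $\cN'$. We choose an unstable segment in the same way. All modifications will be supported in $\cN'$, away from these two segments.

\subsection{Smoothing the singularities}

A \emph{transit} is a piece of orbit near a singularity with $|H|\le h_0$, from the last time that $|s|\ge R_0$ to the first time that $|u|\ge R_0$. Over $n$ iterates containing a transit, the coordinates are related by
\begin{equation}\label{eq:transit}
\tau^u=\tau^s+nL-\Theta(H).
\end{equation}
For $g$ we have $\Theta=-\log|H|$. In general we write $m(H)=-H\Theta'(H)$.

\begin{lemma}\label{lem:surgery}
The flow near a singularity can be replaced by a smooth Hamiltonian flow on a smooth disc, changing it only where $|H|<h_0$ and $|u|,|s|<e^{-4L}R_0$, so that the following holds.
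\begin{enumerate}
\item[(a)] If there are at least three prongs, all equilibria are hyperbolic and $m(H)\ge1$. In each sector, $m(H)$ is constant for small $|H|$. At $o_i$, the constant is $m$ in the \emph{slow} sector between $W^s_i$ and $W^u_i$. It is $2$ in the \emph{fast} sector on the other side of $W^s_i$, and $m-2$ on the other side of $W^u_i$. The additive constant of $\Theta$ in the slow sector can be prescribed modulo $L$.
\item[(b)] If there is one prong, there is no equilibrium. The function $\Theta$ can be any smooth function with $\Theta\ge-\log h_0$ which equals $-\log|H|$ near $|H|=h_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The area form is $d(\text{time})\wedge dH$. So it is enough to give a smooth model near $H=0$, after which the transit times for $H\ne0$ can be prescribed freely.

For $j$ prongs, take $H=yP(x)$ with flow $\dot x=P(x)$, $\dot y=-P'(x)y$. Here $P$ has $j-1$ zeros $x_1<\dots<x_{j-1}$, is affine near each, and satisfies $P'(x_l)=(-1)^{l-1}/m_l$, where $m_2=m-2$ and $m_l=2$ otherwise. This is a row of saddles joined by connections, with $2j$ free separatrices that are alternately stable and unstable. For $j=1$ it is a flow box, which proves (b).

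Integrating $dx/P$ shows that the time spent in a sector is exactly $-(\sum m_l)\log|H|$ plus a constant, for small $|H|$. The sum runs over the saddles on the boundary of the sector. For $j=3$, the two stable separatrices of $x_1$ have the sectors described in (a), with the slow sector on opposite sides, and we identify the appropriate one with $W_i^s$. Lengthening it changes the additive constant. Finally, $\sum m_l>1$, so $\Theta+\log|H|\to\infty$ as $H\to0$. We continue this function monotonically down to zero, which gives $m(H)\ge1$.
\end{proof}

We apply (a) now and let $O$ be the set of saddles. The function in (b) is chosen in Subsection~\ref{ss:feed}. We shift $\tau^u$ and $\tau^s$ so that they vanish at the $z_i$, and we shift $\tau^u$ so that it vanishes at each feeder. We choose the constants so that a transit of the slow sector at $o_i$, taking $n$ iterates from a site on $W^s_i$ to $z_{i+1}$, has
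\begin{equation}\label{eq:link}
H=-\sg_i\big(1+(-1)^im^{-2}\big)\,q^n\,e^{(\tau^u-\tau^s)/m}.
\end{equation}
We call such a transit a \emph{link}, and we call $q^n$ its \emph{depth}.

Consider a transit with $H\neq0$ and $m(H)\ge1$. We describe a tangent direction along it by the projective coordinate $\rho=\sgn(H)\,d\tau^s/d\tau^u$, and we put $t=|H|/m(H)$. Differentiating \eqref{eq:transit} gives
\begin{equation}\label{eq:slopes}
\frac{dH}{d\tau^u}=\frac H{m(H)}-t\rho,\qquad\frac{dH}{d\tau^s}=\frac t\rho-\frac H{m(H)} .
\end{equation}
At the start of the transit, the standard cone has $|\rho|\le C(R_0)|H|$. At the end, $|ds/du|\le C(R_0)(1+|\rho|)|H|$. So for small $h_0$,
\begin{equation}\label{eq:standard}
\begin{gathered}
\text{at the start, the standard cone lies in }\{|\rho|\le0.6\};\\
\text{at the end, the standard cone contains }\{|\rho|\le|H|^{-\gamma/2}\}.
\end{gathered}
\end{equation}

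\subsection{Creating the tangencies}

At a site of sign $\sg$ we use canonical coordinates $(\xi,\eta)$ on arrival and $(\xi',\eta')$ on departure:
\[
\tau^u=A(\xi),\quad\eta=A'(\xi)H,\qquad\tau^s=B(\xi'),\quad\eta'=B'(\xi')H',
\]
where $A(\xi)=\xi-\xi^2/(2m)$ and $B(\xi)=\xi+2.85\,\xi^2/(2m)$. At a feeder we take $A(\xi)=\xi$, and we add the feeder's coordinate $\tau^s$ to $B$.

We change the map $(\xi,\eta)\mapsto(\xi',\eta')$ in a disc of radius $O(\ep_0)$; equivalently, we precompose the dynamics with an area-preserving map supported there. After a diagonal rescaling, the linear part is the rotation by $\sg\pi/2$. We proceed in three steps.

First, by a $C^1$-small change, we make the map linear on the disc of radius $4\ep_0$. Second, inside the disc of radius $\ep_0$ we replace it by the twist which rotates the circle of radius $\varrho$ by $\sg\omega(\varrho)$. Here $\omega=0$ near $0$, $\omega=\pi/2$ near $\ep_0$, and $\varrho\,\omega'\ge0$ is bounded by a small constant independent of $\ep_0$. Third, we precompose with a shear
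\[
(\xi,\eta)\mapsto(\xi,\eta+\Psi(\xi)),\qquad\sg\Psi'\ge0,
\]
whose Hamiltonian we cut off between the radii $3\ep_0$ and $4\ep_0$. Near the site, the resulting map is just this shear. The profile $\Psi$ is chosen in Section~\ref{s:chains}. It is $C^1$-close to $\sg\xi^K$, and at the $z_i$ it satisfies $|\Psi|\le|\Psi'|/2$.

At polar angle $\phi$, the twist has
\[
\sg\,\partial_\xi\eta'=|c_z|\big(\sin\omega+\varrho\,\omega'\cos\phi\cos(\phi+\sg\omega)\big)\ge\tfrac12|c_z|\sin\omega,
\]
because the product of cosines is at least $-\sin^2(\omega/2)$. We call a visit to the modified disc a \emph{passage}. Its \emph{stiffness} is
\[k=|\Psi'(\xi)|+\min(\sg\,\partial_\xi\eta',c_0),\]
where the derivative is that of the map before the shear is added, and $c_0$ is a small constant independent of $\ep_0$. Thus
\begin{equation}\label{eq:mismatch}
|\eta'-\eta|\le|\Psi(\xi)|+C(|\xi|+|H|)\,k,
\end{equation}
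and at the $z_i$ the right side is at most $k$. A passage through $z_i$ is \emph{strong} if $k\ge|H|^{1-\gamma}$, and \emph{weak} otherwise. Primes will refer to the transit which follows a passage.

\begin{lemma}\label{lem:riccati}
Consider a passage through $z_i$.
\begin{enumerate}
\item[(a)] If $|\rho|\le1.3$, then $|\rho'|\le(1.83-1.01|\rho|)^{-1}$ in the slow sector and $|\rho'|\le2$ in the fast one.
\item[(b)] If the passage is strong and $|\rho|\le|H|^{-\gamma/2}$, then $|\rho'|\le0.6$ in the slow sector and $|\rho'|\le2$ in the fast one.
\end{enumerate}
The conclusion of (b) also holds at a feeder when the incoming direction has $|d\eta/d\xi|\le k/2$.
\end{lemma}

\begin{proof}
By \eqref{eq:slopes} and the choice of $A$, the incoming slope satisfies $|d\eta/d\xi|\le1.001\,t|\rho|+3t/m$. By the choice of $B$, up to factors $1+O(\ep_0)$,
\[
t'/\rho'=d\eta'/d\xi'+1.85\,\sg t'
\]
in the slow sector. In the fast sector the same holds with $1-5.7/m$ in place of $1.85$. The sign of the last term is the same on both sides of the separatrix; this is the purpose of having two sectors with different speeds.

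If $\sg\,\partial_\xi\eta'\le2c_0$, the derivative of the twist is close to the identity, so $\sg\,d\eta'/d\xi'\ge0.997k-1.003|d\eta/d\xi|$. Otherwise $|d\eta'/d\xi'|\ge1.5c_0$. In both cases,
\[
|t'/\rho'|\ge0.99k+1.84t'-1.01t|\rho|-10^{-3}t,
\]
with $0.99$ in place of $1.84$ in the fast sector. This gives (b), and the argument at a feeder is the same. For (a) we use $k\ge|\eta'-\eta|$. In the slow sector it gives $0.99k+1.84t'-10^{-3}t\ge1.83\max(t,t')$, and in the fast sector it gives $k+t'\ge0.49|H|$.
\end{proof}

\section{The chains}\label{s:chains}

\subsection{The spine}

Number the one-pronged singularities $j=1,\dots,n_1$. For $n\ge0$, let $d_{j,n}$ be the largest power of $q$ below $d_*^{(1+\mu)^{n+j/n_1}}$. For small $d_*$, any two of these numbers have a very large ratio. We begin with the profile $\Psi_0=\sg_i\xi^K$ at $z_i$, and $\Psi_0=\xi^K+d_{j,0}^{1-1/K}\xi$ at the $j$th feeder.

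The $j$th \emph{spine} is an orbit which arrives at the $j$th feeder with $H=0$ and then visits $z_1,z_2,\dots$ in turn. We call its passages \emph{nodes} and number them $0,1,2,\dots$. The link from node $i$ to node $i+1$ is to have depth $d_{j,\lfloor i/20\rfloor}$. By \eqref{eq:link}, the momenta $\eta_i'$ and $\eta_{i+1}$ are explicit analytic functions of $(\xi_i,\xi_{i+1})$, and the orbit equations are
\begin{equation}\label{eq:orbit}
\Psi_0(\xi_i)=\eta_i'-\eta_i,\qquad\eta_0=0 .
\end{equation}

We call the sites $z_{10},z_{30}$ \emph{walls} and the sites $z_0,z_{20}$ \emph{gates}. Let $d$ be the larger depth adjacent to node $i$. For small $\xi$, the right side of \eqref{eq:orbit} has absolute value approximately
\begin{equation}\label{eq:heights}
2d\ \text{ at a wall},\qquad d\ \text{ at a gate or feeder},\qquad2m^{-2}d\ \text{ otherwise}.
\end{equation}
Its derivatives are $O(d)$. Applying $\Psi_0^{-1}$ therefore turns \eqref{eq:orbit} into a contraction on small sequences. So the spine exists. Its positions $\xi_i^*$ satisfy $|\xi_i^*|\asymp d^{1/K}$ and $|\Psi_0'(\xi_i^*)|\asymp d^{1-1/K}$.

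\subsection{The linear model of a level}

A \emph{level} consists of twenty consecutive links of a spine with the same depth $d$. We renumber its nodes $0,\dots,20$. Primes on parameters now refer to the next level. Until the end of Subsection~\ref{ss:dents}, and in Subsection~\ref{ss:long}, constants do not depend on $d_*$ or on the level.

Each level has a length scale $\ell\asymp d^{4/K}$. It equals $d^{4/K}$ at the first level and is defined inductively below. We set
\[
\ep=d^\mu,\qquad\Lambda=\ell/d'^{\,4/K}\asymp\ep^{-4/K},\qquad w=\ep^{3/2}.
\]
Thus $\ell\asymp\ep^{800}$, $d^{-1/K}=\ep^{-200}$ and $d^{-\gamma}=\ep^{-100}$. Only absolute powers of $\Lambda$ will occur. Since $K$ is large, they are all below $\ep^{-1/100}$.

We will change $\Psi_0$ near each $\xi_i^*$, keeping its value there. In the variables $x_i=(-1)^i(\xi_i-\xi_i^*)/\ell$, the linearization of the orbit equations is
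\begin{equation}\label{eq:jacobi}
x_{i+1}+x_{i-1}=c_ix_i\quad(1\le i\le19,\ i\ne10),\qquad x_{11}-x_9=c_{10}x_{10},
\end{equation}
where $c_i=1.85+m|\Psi'(\xi_i^*)|/d$. We have suppressed factors $1+O(m^{-2})$ in the coefficients. They only perturb the numerical values below, and the definitions that follow refer to the exact linearization.

Let $a$ and $b$ be the solutions with $(a_0,a_1)=(1,m^2)$ and $(b_0,b_1)=(0,1)$. We take $c_{10}=\Lambda$, and $c_i=1.9$ for $i\ne9,10,19$. We choose $c_9$ and $c_{19}$ so that
\[
a_{10}=0,\qquad b_{20}=\ep\,a_{20}.
\]
With $\cos\phi=0.95$, the numbers $a_1,\dots,a_9$ are nearly proportional to $\sin\phi,\dots,\sin9\phi$, which are positive. The same is true of $a_{11},\dots,a_{19}$ and of $b_{11},\dots,b_{19}$. Hence $c_9$ and $c_{19}$ are close to $\sin8\phi/\sin9\phi\approx2.02$.

The Wronskian $a_ib_{i+1}-a_{i+1}b_i$ is close to $1$ for $i\le9$ and close to $-1$ for $i\ge10$. It follows that
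\[
a_i\asymp1\ (i\ne10,20),\qquad a_{20}\asymp\Lambda^{-1},\qquad b_i\asymp1\ (1\le i\le10),\qquad b_i\asymp\Lambda\ (11\le i\le19).
\]
We put $\ell'=a_{20}\ell$, which is indeed comparable to $d'^{\,4/K}$.

The general solution of \eqref{eq:jacobi} is $x_i=l_i(X,Y):=a_iX+b_iY$. Put
\[
n_i=(-b_i,a_i)\ \ (i\le9),\qquad n_i=(b_i,-a_i)\ \ (i\ge10).
\]
Increasing $c_i$ by $\kappa\ge0$ acts on $v=(X,Y)$ as the shear
\begin{equation}\label{eq:shear}
v\mapsto v+\kappa'\,l_i(v)\,n_i,\qquad\kappa'\asymp\kappa .
\end{equation}
The ratio $b_i/a_i$ increases up to $i=10$ and decreases afterwards. Together with the sizes above, this gives
\begin{equation}\label{eq:positive}
l_j(n_i)\ge c\qquad\text{if }i\le9\text{ and }i<j\le19,\quad\text{or if }11\le i<j\le20 .
\end{equation}

\subsection{The profiles}\label{ss:dents}

We first prescribe a one-parameter family of orbits, called the \emph{arc}. In each level we set $x_i=a_iX$ for $i\ne11$. We determine $x_{11}$ by requiring that $\eta'_{10}-\eta_{10}$ not depend on $X$. The parameter $X$ is the same in all levels, since $\ell'=a_{20}\ell$.

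At each node other than a wall, define $\psi_i$ by $\psi_i(\xi_i)=\eta'_i-\eta_i$ along the arc, with $\eta_0=0$ at the feeder. At a wall, let $\psi_{10}$ be affine, with value $\Psi_0(\xi^*_{10})$ at $\xi_{10}^*$ and with slope corresponding to $c_{10}=\Lambda$. Then the arc solves the orbit equations for these profiles, and they realize the chosen $c_i$.

Each $\psi_i'$ has the sign of its site. We have $|\psi_i'|\asymp\Lambda d$ at walls and gates, and $|\psi_i'|\approx md$ at the feeder. At the other nodes, $0.04d/m\le|\psi_i'|\le d/m$. Derivatives of order $j$ are $O(d\Lambda^j)$. At a gate, $d$, $\ell$ and $\Lambda$ always refer to the level which ends there.

Each level carries intervals $I\subset J$ and numbers $\beta^\pm$. At the first level,
\[
I=[-2.1,2.1],\qquad J=[-3,3],\qquad\beta^+=0.9,\qquad\beta^-=1.1 .
\]
From one level to the next, $I$ grows and $J$ shrinks by $\ep^{1/2}$ at each end, while $\beta^+$ decreases and $\beta^-$ increases by $\ep^{1/2}$. So we always have $I\subset[-2.2,2.2]$, $J\supset[-2.9,2.9]$, $\beta^+\ge\frac12$ and $\beta^-\le2$. The \emph{cores} of the nodes are the intervals
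\[
x_0\in J,\qquad|x_i|\le\Lambda^3\ (1\le i\le9),\qquad-\Lambda^4\le\frac{x_{10}}{b_{10}}\le w,\qquad|x_i|\le\Lambda\ (11\le i\le19).
\]
The \emph{layers} are the two intervals of $\xi$-length $\ell^3$ adjacent to a core.

We now define $\Psi$. It equals $\Psi_0$ outside the disjoint intervals $|\xi-\xi_i^*|\le d^{2/K}$, and it equals $\psi_i$ on each core. On each layer, $\Psi'$ passes from $\psi_i'$ to $\Psi_0'$ by a rescaled monotone cutoff. On the rest of the interval, $\Psi'/\Psi_0'\in[\frac12,2]$, with one bump on each side to match the values of $\Psi_0$. This is possible because $\Lambda^4\ell\ll d^{2/K}$.

The change at one node has $C^{r+1}$ norm at most $Cd^{1-1/K}\ell^{-3r}\le d^{1/2}$, so $\Psi\in C^{r+1}$. By \eqref{eq:heights}, $|\Psi|\le|\Psi'|/2$ at the $z_i$. For orbits near the spine, a passage through a core at $z_i$ is weak, and a passage outside the core and its layers is strong.

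On departure from node $0$ of a level we use coordinates $(X,Y)$. Here $X=x_0$, and $Y$ is the difference between $\eta_0'$ and its value on the arc at the same $\xi_0$, scaled so that $\partial_Yx_1=1$ at the origin. These agree to first order with the coordinates of the linear model.

Let $F(X,Y)=(X',Y')$ be the map to the next level obtained with the profiles $\psi_i$. It fixes each point $(X,0)$ and has constant Jacobian $-1/\delta$, where $\delta\asymp\ep\Lambda^{-2}$. After rescaling by $\ell$, every link, every profile $\psi_i$, and the map $(X,Y)\mapsto(X',\delta Y')$ have second and third derivatives $O(\ell\Lambda^C)$. On $Y=0$ we have $\partial_XX'=1$, $\partial_XY'=0$ and $\delta\,\partial_YY'=-1$. So for $|X|\le4$ and $|Y|\le\Lambda^2$,
\begin{equation}\label{eq:F}
\begin{aligned}
\partial_XX'&=1+O(\ep^{790}),&\partial_YX'&=\ep+O(\ep^{790}),\\
\delta\,\partial_XY'&=O(\ep^{790}Y^2),\qquad&\delta\,\partial_YY'&=-1+O(\ep^{790}).
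\end{aligned}
\end{equation}

\begin{definition}[The cones of a level]\label{def:K}
Let $\Gamma$ be the sector spanned by $(1,-\ep^{1/4})$ and $(0,1)$ in the $(dX,dY)$ plane. For $|X|,|Y|\le\ep^{-3/2}$ we define $\cK(X,Y)$ as follows.
\begin{enumerate}
\item[(a)] If $X\in J$ and $Y\ne0$, write $dh=dY/Y$ and set
\[\cK=\{dh\ge-\ep^{400}|Y|\,dX,\ \ dX\ge\beta\,dh\}.\]
Here $\beta=\ep^{-2}$ if $Y\le-\ep^{1/3}$. Otherwise, $\beta=-\beta^-$ for $X\in I$ and $\beta=\beta^+$ for $X\notin I$.
\item[(b)] If $X\notin J$, then $\cK=\Gamma$ for $Y<w/2$, and $\cK=\Gamma\cap\{dY\ge-2\ep^{400}Y^2dX\}$ for $Y\ge w/2$.
\end{enumerate}
\end{definition}

Over $I$, these cones allow a curve to fold across $Y=0$ like the parabola $X=Y^2$. Two properties are immediate from the definition:
\begin{align}
&\text{if }X\notin I\text{ or }Y\le-\ep^{1/3},\text{ then }\cK\subset\Gamma;\label{eq:P1}\\
&\text{if }Y\ge w/2,\text{ then }\cK\text{ lies in the sector spanned by }(1,-2\ep^{400}Y^2)\text{ and }(-2,Y).\label{eq:P2}
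\end{align}

\subsection{Feeding the folds into the chains}\label{ss:feed}

Fix a one-pronged singularity, and let $d,\ell,\ep$ refer to the first level of its chain. On its unstable separatrix, between the surgery and the end of the transit, choose a $\tau^u$-interval of length $L$. We center it at a point $\tau_c$ of the backward orbit of the first point of the spine.

We squeeze most of this interval onto the arc. Let $\tau\mapsto\tau+v(\tau)$ be a diffeomorphism of the interval which is the identity near its ends. On the middle $95\%$, let it be the linear contraction about $\tau_c$ with ratio $8\ell/L$. We extend it to the area-preserving map $(\tau,H)\mapsto(\hat\tau,\hat H)$ given by
\[
\hat\tau=\tau+v(\tau)\zeta'(\hat H),\qquad H=\hat H+v'(\tau)\zeta(\hat H).
\]
Here $\zeta$ is supported in $[-h_3,h_3]$ and $\zeta(y)=y$ near $0$. We also require $-c\le\zeta'\le1$ and $|\zeta\zeta''|\le c$, for a small $c$ depending on $v$. A cutoff which varies slowly in $\log|y|$ achieves this.

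These bounds give $\partial_\tau\hat\tau\ge c$ and $|\partial_\tau\hat H|\le Ch_3$ at fixed $H$, with constants depending on $v$. We choose $h_3$ so small that all sufficiently horizontal vectors have images of slope at most $d^2$. Points which then reach the feeder with $|X|\le3.5$ come from the region where $v$ is affine. There $\hat H$ is an increasing function of $H$ alone, vanishing at $0$.

We now apply Lemma~\ref{lem:surgery}(b), with $m_*$ very large and then $h_2$ very small. We take $\Theta$ even, with $m(H)=0$ for $|H|\le h_2$. We let $m(H)$ increase to $m_*$ at $|H|=(1+m_*^{-2})h_2$, equal $m_*$ up to $h_1$, and be at least $1$ beyond. On transits with $|H|\le h_1$, define
\[
x=\tfrac8L\big(\tau^u-\tau_c+\tfrac12(\Theta(H)-\Theta(0))\big)\in\R/8\Z,\qquad h=\log|H|,
\]
where $\tau^u$ is measured before the squeeze. By \eqref{eq:transit}, the corresponding coordinate for the inverse map is a constant minus $x$. We adjust $\Theta(0)$ so that it is $4-x$.

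For $H\ne0$, the \emph{middle cone} is
\[
\{dh\ge0,\ dx\ge-dh\}\ \text{ if }|x|\le2,\qquad\{dh\ge0,\ dx\ge dh\}\ \text{ otherwise}.
\]
Either formula may be used at $|x|=2$. The complement of the middle cone is the middle cone of the inverse map. This is the only point at which the forward and backward constructions interact.

\begin{lemma}\label{lem:feed}
After the squeeze, the middle cone lies in $\{|d\hat H|\le d^2|d\hat\tau|\}$, unless $|X|\le2.1$ and $|\hat H|\le d^2$. If $|X|\le3.5$, its image under the feeder with profile $\psi_0$ satisfies the inequalities of Definition~\ref{def:K}(a).
\end{lemma}

\begin{proof}
We have $\frac8Ld\tau^u=dx+\frac4Lm(H)\,dh$. With the profile $\psi_0$, the coordinate $Y$ is a positive multiple of $\hat H$. So the inequality $dh\ge0$ is preserved where $|X|\le3.5$.

If $m(H)=m_*$, then $0\le dh\le Cm_*^{-1}d\tau^u$, and both claims follow for large $m_*$. Otherwise $|H|\le2h_2$. Then $|X-x|\le C/m_*$ and $dX\ge dx$ wherever $|X|\le3.5$, which gives the second claim. If $|x|\le2$, we are in the exceptional case of the first claim. If not, $0\le dh\le C\,d\tau^u$, so the slope before the squeeze is $O(h_2)$.
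\end{proof}

This completes the definition of $f$. The new surface is diffeomorphic to $S$, and by Moser's theorem we may identify its area form with a multiple of the given one. The map $f$ is a composition of the cut-off shears, which are time-one maps of $C^{r+1}$ Hamiltonian fields, with a $C^\infty$ area-preserving map. The latter differs from $g$ only in discs, so it is isotopic to the identity. By Moser's argument, the isotopy can be taken area-preserving. Concatenating these isotopies gives a periodic divergence-free $C^r$ field with time-one map $f$.

\section{Invariant cones}\label{s:cones}

An \emph{excursion} is a maximal sequence of transits joined by passages. Outside excursions, $f=g$. An excursion may visit the sites of the inverse map, then make a one-pronged transit, and then visit the forward sites; any of these parts may be absent. By symmetry we consider only the forward part.

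A \emph{run} is a maximal sequence of consecutive weak passages. We divide an orbit into blocks at the following \emph{cuts}.
\begin{itemize}
\item Each time which is not interior to an excursion is a cut. It carries the standard cone.
\item The end of a transit which precedes a strong passage is a cut, unless the passage is at a wall and the nine previous passages are weak. It carries the cone $\{|\rho|\le|H|^{-\gamma/2}\}$.
\end{itemize}
At the cuts defined in the same way for the inverse map, we use the complementary cones.

\subsection{Runs are short or follow a spine}

We call a link \emph{captured} if it has the depth of a link of a spine and joins two weak passages in the cores or layers of the corresponding nodes.

\begin{lemma}\label{lem:runs}
A run without a captured link has at most four passages. If a run has a captured link, then all its links are captured by the same spine. In that case the passages just before and after the run are within $d^{2/K}$ of the spine, and the links leading to them have the depths of the spine.
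\end{lemma}

\begin{proof}
Consider a passage interior to a run. Both adjacent transits are links, say of depths $q^n$ and $q^{n'}$. By \eqref{eq:link}, if $n\ne n'$ then $|\eta'-\eta|$ is approximately $\max(q^n,q^{n'})$. If $n=n'$, it is approximately $2q^n$ at a wall and $2m^{-2}q^n$ elsewhere. In all cases $|\eta'-\eta|\ge c|H|$.

Suppose that $\xi$ is outside all cores and layers. Then $k\ge c|\xi|^{K-1}$ and $|\Psi|\le C|\xi|k$. Since the passage is weak, \eqref{eq:mismatch} gives
\[
|\eta'-\eta|\le C|H|^{(1-\gamma)K/(K-1)}.
\]
This is impossible because $\gamma<1/K$. If $\xi$ is in a core or layer but the twist is active, then $|H|$ is bounded below independently of $d_*$, and \eqref{eq:mismatch} again gives $|\eta'-\eta|\ll|H|$.

So the passage is through a core or layer, and $\eta'-\eta=\Psi(\xi)$. Compare with \eqref{eq:heights}, using $q\le m^{-4}$ and, at a gate, the sign of $\eta'-\eta$. We find that the incoming link has the depth prescribed at that node. Except at a gate, so does the outgoing link. The depths $d_{j,n}$ are distinct, so a link between two interior passages is captured unless it leaves a gate. A run of five passages has two consecutive such links. This proves the first claim.

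Now take a captured link. By \eqref{eq:orbit} with the profiles $\Psi$, the neighboring passages exist and are within $\ell\ep^{-2}\ll d^{2/K}$ of the spine. If one of them is weak, it lies in the core or a layer, and we can continue.
\end{proof}

\subsection{Passing through a level}\label{ss:long}

\begin{lemma}\label{lem:level}
Suppose that an orbit and a direction satisfy one of the following conditions.
\begin{enumerate}
\item[(A)] They leave node $0$ of a level with $|X|,|Y|\le\ep^{-3/2}$ and with the direction in $\cK(X,Y)$.
\item[(B)] They start in the cone of a cut just before node $i$, where $1\le i\le19$, and the link from node $i+1$ to node $i+2$ is captured.
\end{enumerate}
Then either they reach a cut no later than their arrival at node $21$, with $|\rho|\le\ep^{-3}$, or they satisfy (A) at the next level.
\end{lemma}

\begin{proof}
We describe positions and tangent vectors $v=(dX,dY)$ in the coordinates of the linear model. On arrival at node $j$ we have $|\rho|\asymp|l_{j-1}(v)/l_j(v)|$.

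In each step, the derivative differs from the model by a relative error $O(\ep^{790})$. A layer moves the point by even less. Outside a core, the extra stiffness acts by \eqref{eq:shear} with $0\le\kappa\le C\ep^{-200}$. A weak passage has $\kappa\le C\ep^{-100}$, and a strong one has $\kappa\ge c\ep^{-100}$. We will not mention the errors when they are smaller than the margins in our inequalities. This leaves only points very close to $Y=0$, which we treat with \eqref{eq:F}.

In case (B), the cone of the cut has $|l_{i-1}|\le C\ep^{-50}|l_i|$. So we leave node $i$ with
\begin{equation}\label{eq:reset}
0<l_i(v)\le C\ep^{100}\,l_{i+1}(v),
\end{equation}
that is, essentially in the direction $n_i$.

\medskip\noindent\textbf{Step 1 (nodes $1$ to $9$).}
Call the orbit \emph{central} if it starts as in (A) and passes nodes $1,\dots,9$ through their cores.

Suppose that it starts as in (A) and is not central. Then $|X|+|Y|\ge c\Lambda^3$. By \eqref{eq:P1} and \eqref{eq:P2}, the direction starts in the sector spanned by $(1,-\ep^{1/4})$ and $(-\Lambda^{-2},1)$. On this sector,
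\begin{equation}\label{eq:step1}
l_j(v)\ge c|v|\qquad\text{for }1\le j\le19,\ j\ne10 .
\end{equation}
A layer at node $i\le9$ therefore adds a positive multiple of $n_i$. By \eqref{eq:positive}, this preserves \eqref{eq:step1} for $j>i$.

In case (B) with $i\le9$, we again have $|X|+|Y|\ge c\Lambda^3$. Now \eqref{eq:step1} holds for all $i<j\le19$, including $j=10$. In both cases, any cut up to the arrival at node $10$ is reached with $|\rho|\le C$. Recall that in case (A) the arrival at node $10$ is not a cut.

\medskip\noindent\textbf{Step 2 (the wall).}
There are three cases.

\emph{The wall is strong.} In case (A), nodes $8$ and $9$ are weak, so $|Y|\le C\Lambda^3$. The point is outside the core of the wall, so $Y\ge w/2$. By \eqref{eq:P2} and Step 1, the direction lies between $(1,-3\ep^{400}Y^2)$ and $(-\ep^{-2},1)$. The wall acts by $dX\mapsto dX+\kappa'dY$, where $c\ep^{-100}\le\kappa'\le C\ep^{-200}$. Afterwards,
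\begin{equation}\label{eq:flat}
Y\ge w/2,\qquad dX>0,\qquad-4\ep^{400}Y^2\le dY/dX\le\ep^{99}.
\end{equation}
In case (B) with $i=10$, the captured link gives $|Y|\le C\Lambda$, and \eqref{eq:flat} follows from \eqref{eq:reset}.

The wall may move $X$ a long way, but the next position is within $\ell\ep^{-201}\ll d^{2/K}$ of the spine. If node $11$ is strong, we reach it with $|\rho|\le1$. Otherwise $|X|\le C\Lambda^4$, and we go on to Steps 3 and 4.

\emph{The wall is weak and the orbit is not central.} Nodes $11$ and $12$ cannot both be weak, since that would force $|X|+|Y|\le C\Lambda^2$. A layer of the wall is met only with $dY\ge-\ep^{300}|v|$, by \eqref{eq:P2} in case (A) and by Step 1 in case (B). So \eqref{eq:step1} persists for $j=11,12$, and we reach a cut with $|\rho|\le\Lambda^C$.

\emph{The wall is weak and the orbit is central.} Then $Y\le2w$. There is extra stiffness only if $Y$ is very close to $w$. In that case the shear turns $\cK$ clockwise, and by \eqref{eq:P2} it changes the slope of the lower edge only by a factor $1+o(1)$. We go on to Steps 3 and 4.

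\medskip\noindent\textbf{Step 3 (nodes $11$ to $19$, some core is missed).}
This step includes case (B) with $i\ge11$. Some $|x_i|$ is at least $\Lambda$, so
\begin{equation}\label{eq:far}
|X|\ge4\quad\text{or}\quad|Y|\ge c .
\end{equation}
The direction starts in $\Gamma$ or close to $n_i$. For a central orbit with a weak wall, this follows from \eqref{eq:P1} and $Y\le2w$. In the other cases it follows from \eqref{eq:flat} or \eqref{eq:reset}.

On $\Gamma$ we have $l_j\ge c|v|$ for $11\le j\le19$, and $l_{20}=a_{20}(dX+\ep\,dY)\ge c\ep\Lambda^{-1}|v|$. Layers add positive multiples of the $n_i$. By \eqref{eq:positive}, we have $l_j\ge c\ep\Lambda^{-1}|v|$ on arrival at each node $j\le20$. So a cut there has $|\rho|\le\ep^{-2}$.

Suppose instead that all passages up to and including the gate are weak. Then $|Y|\le C\Lambda$, and $X+\ep Y$ lies in $J'$ up to a negligible error. Hence $X\in J$, and $|Y|\ge c$ by \eqref{eq:far}. For a central orbit with a weak wall we then have $Y\le-c$, and Definition~\ref{def:K}(a) gives $dY\le\ep^{300}dX$. So in every case the initial slope is at most $\ep^{99}$, and layers only decrease it.

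After the gate, $dX'>0$ and $dY'\ge-\ep^{90}dX'$, while $|Y'|\ge c/\delta$. Thus node $21$ is strong, and we reach it with $|\rho|\le1$.

\medskip\noindent\textbf{Step 4 (nodes $11$ to $19$, all cores are hit).}
Now $|Y|\le C\Lambda$, so $|X'-X|\ll\ep^{1/2}$.

If the gate is strong, then $X'\notin J'$ and so $X\notin I$. By \eqref{eq:P1} or \eqref{eq:flat}, the direction is in $\Gamma$. We reach the cut with $|\rho|\le\ep^{-2}$, as in Step 3.

If the gate is weak, then $X\in J$ and $Y'$ is close to $-Y/\delta$, so $|Y'|\le\ep^{-3/2}$. We first ignore any extra stiffness at the gate and verify Definition~\ref{def:K}(a) at the next level. The inequality $dh\ge-C\ep^{400}|Y|\,dX$ is enough for the first condition there, because $C\delta\ep^{400}\le\ep'^{\,400}$.
\begin{itemize}
\item If the wall was strong, \eqref{eq:flat} gives $-5\ep^{400}|Y|\,dX'\le dh'\le\ep^{90}dX'$. This suffices for each of the values of $\beta$.
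\item If the wall was passed in its core, the level acts by $F$. By \eqref{eq:F}, its derivative in the coordinates $(dX,dh)$ is
\[
\begin{pmatrix}1+O(\ep^{700})&O(\ep\Lambda)\\O(\ep^{700}|Y|)&1+O(\ep^{700})\end{pmatrix}.
\]
The edge $(1,-\ep^{400}|Y|)$ keeps a slope of at least $-2\ep^{400}|Y|$. In the edge $(\beta,1)$, the value of $\beta$ changes by less than $\ep^{1/2}$ if $|\beta|\le2$, and it stays above $1$ if $\beta=\ep^{-2}$. Moreover, $X'\notin I'$ implies $X\notin I$. Finally $Y'\ge-3w/\delta>-\ep'^{\,1/3}$, so the largest value of $\beta$ is not required.
\item If the wall was weak and passed in its layer, the same argument applies. Here $Y$ is close to $w$, so the errors of the linear model are negligible, and the extra shear only increases $\beta$.
\end{itemize}
If the gate is passed in its core, we are done. If it is passed in a layer, then $X'\notin J'$. The layer moves $Y'$ negligibly and increases $dY'/dX'$, keeping $dX'>0$. The direction therefore satisfies Definition~\ref{def:K}(b).
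\end{proof}

\subsection{Proof of Proposition~\ref{prop:blocks}(i) and (ii)}

Follow a direction to the next cut, starting from the cone of a cut in the forward part of an excursion, or from a middle cone that goes on to a feeder. Let $H$ belong to the last transit. We claim that the direction arrives with
\begin{equation}\label{eq:arrival}
|\rho|\le|H|^{-\gamma/4},
\end{equation}
after a time $T\asymp\log(1/|H|)$ and at most $C\log(2T)$ transits.

Suppose first that the run which follows has no captured link; it may be empty. By \eqref{eq:standard} or Lemma~\ref{lem:riccati}(b), it begins with $|\rho|\le0.6$, unless a fast transit ends the excursion at once with $|\rho|\le2$. At a feeder we use Lemma~\ref{lem:feed} and $k\ge cd$. The exceptional points of that lemma do not arise here, since they pass nodes $1$ and $2$ in their cores.

By Lemmas~\ref{lem:runs} and~\ref{lem:riccati}(a), at most four weak passages follow. After them $|\rho|$ is bounded successively by $0.82$, $1$, $1.22$ and $1.7$, or by $2$ if the orbit leaves through a fast sector. This proves \eqref{eq:arrival}. A weak passage has $|H'|\le C|H|^{1-\gamma}$, so the last transit takes a definite fraction of the total time.

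Suppose next that the run has a captured link. By Lemma~\ref{lem:runs}, it is preceded by a strong passage or a feeder near the spine. A strong passage at one of the nodes $1,\dots,19$ gives condition (B) of Lemma~\ref{lem:level}. A strong gate gives $X\notin J$, $dX>0$ and $dY>0$, which is condition (A).

A feeder also gives (A). In its core we use Lemma~\ref{lem:feed}, and in its layers we argue as at the end of Step 4. Beyond the layers, the incoming slope is at most $d^2$ and the feeder acts as a strong gate does.

We now apply Lemma~\ref{lem:level} repeatedly. It gives \eqref{eq:arrival}, because $\ep^{-3}\ll d^{-\gamma/4}$. The durations of successive levels grow geometrically, which gives the bounds on the time and on the number of transits.

The cone at the final cut contains $\{|\rho|\le|H|^{-\gamma/2}\}$. So the contraction coefficient is at most $|H|^{\gamma/4}\le e^{-cT}$, and the angular gap is at least $e^{-CT}$. An orbit which makes a one-pronged transit with $|H|\le h_1$ and misses the feeder leaves in bounded time. By Lemma~\ref{lem:feed}, its middle cone then lies well inside the standard cone.

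The same statements hold for the inverse map and the complementary cones. For a block containing a middle cone, we compose the two halves. Outside excursions, the blocks are single steps of $g$. This proves (i). Each transit, together with the trip to the next site, spends a bounded time outside a given neighborhood of $O$. This proves (ii).

We call an orbit \emph{regular} if it is not in $O$, all its transits have $H\ne0$, and all its blocks are finite. An orbit which makes a one-pronged transit with $H=0$ has $|x|\le2$ or $|4-x|\le2$, so it follows the arc of a chain forever in one time direction. Every other nonregular orbit converges to $O$ or passes through infinitely many levels without a cut, again in one time direction. In all cases it spends asymptotically all of that half of its time near $O$. By the ergodic theorem, such orbits are null for every ergodic measure not supported on $O$.

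\section{Separation of orbits and the homoclinic class}\label{s:sep}

\subsection{Proof of Proposition~\ref{prop:blocks}(iii)}

The idea is that the difference of two orbits obeys the same estimates as a tangent vector, provided the orbits agree in a small amount of data.

\medskip\noindent\textbf{Step 1 (records).}
Fix a small $\ep_1>0$, after all other constants. Given the size of $H$ before a passage, divide the $\xi$-axis into intervals on which $\log(|\Psi'|+|H|)$ varies by at most $\ep_1$. Subdivide further at the ends of the cores and layers of those nodes for which $d\ge|H|^2$. There are $O(\log\log(1/|H|))$ such nodes. Each contributes $O(\log(1/|H|))$ to the total variation, and the remaining nodes contribute a bounded amount in all. So $O(\log^2(1/|H|))$ intervals suffice.

The record of a block consists of the following data.
\begin{itemize}
\item For each transit: its sector and duration, and its values of $\log|H|$, $\tau^s$ and $\tau^u$ to precision $\ep_1$.
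\item For each passage: whether it is weak, and the interval containing $\xi$.
\item For each level entered with $X\in J$: the sign of $Y$ and the integer part of $\log|Y|$.
\end{itemize}

All these logarithms are $O(T)$. This needs an argument only at a one-pronged transit with very small $|H|$. There we may assume $|x|\le2$, by symmetry. The orbit then passes level after level in the cores until $|Y|\ge w/2$, and each level multiplies $|Y|$ by a factor between $1$ and $\ep^{-2}$. Hence $\log(1/|H|)\le CT$. Every other value of $Y$ in the list either comes from this one by maps $F$, or is at least $\ep$ in absolute value.

There are $O(\log(2T))$ items, each with polynomially many values. This gives the bound on the number of records.

\medskip\noindent\textbf{Step 2 (differences of orbits).}
Let $x$ and $y$ start blocks with the same record. Factor $f^T$ into the steps used above: changes of coordinates, transits, twists, shears, squeezes and, where Step 4 of Lemma~\ref{lem:level} uses it, the map $F$. Each step carries the difference of the two points to the next difference, by the average of its derivative over the segment joining them. Let $M$ be the product of these averages. Then $f^Ty-f^Tx=M(y-x)$ in flat coordinates.

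We claim that the proof of (i) applies to $M$, with the cones of the orbit of $x$. There are three groups of estimates to check.
\begin{itemize}
\item \emph{Lemma~\ref{lem:riccati} and \eqref{eq:standard}.} Along the segment, $H$ changes by a factor $1+O(\ep_1)$. The averaged stiffness differs from $k$ by $O(\ep_1)(k+|H|)$. For the shear, this is the choice of intervals. For the twist, it holds because $k+|H|$ is bounded below where the twist is active. The numerical inequalities have room for these errors.
\item \emph{Lemma~\ref{lem:feed}.} In the coordinates $(\tau,\log|H|)$, the transit and the squeeze have bounded second derivatives. Averaging preserves the fact that $d\hat H$ is a positive multiple of $dH$ where $|X|\le3.5$. All the other inequalities have room.
\item \emph{Lemma~\ref{lem:level}.} Both points lie in the same core or layer, or in the same interval beyond the layers. So the averaged extra stiffness obeys the same bounds. The errors of the linear model are bounded uniformly on the segments. Finally, \eqref{eq:F} survives averaging because $|Y|$ changes by a bounded factor along the segment.
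\end{itemize}
Thus $[M\cC(x):\cC(f^Tx)]\le e^{-cT}$. Each transit or passage changes the determinant by a bounded factor, so $|\log\det M|\le C\log(2T)$. By \eqref{eq:Q}, if $T>T_0$ and $T_0$ is large, then $M$ at least doubles $Q_\cC$ on the cone. Likewise, $M^{-1}$ at least doubles $|Q_\cC|$ on the complementary cone.

\medskip\noindent\textbf{Step 3 (conclusion).}
Let $x,y$ be as in (iii). On a block of $x$ with $T\le T_0$, the difference of the two orbits is transported by a matrix within $C(T_0)\varrho$ of $Df^T$. For small $\varrho$, the angular gap in (i) gives the conclusion of Step 2, with $2$ replaced by a constant greater than $1$.

Suppose that $x\neq y$. At a cut, their difference lies either in the cone or in its complement. So $|Q_\cC|$ of the difference tends to infinity along the cuts in one time direction. But it is bounded at the cuts where $T^*$ is bounded, a contradiction.

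\subsection{Proof of Proposition~\ref{prop:blocks}(iv)}

By \eqref{eq:growth}, the area has nonzero Lyapunov exponents. Take a typical point $x$ and a local unstable curve $W$ through it. By absolute continuity, $W$ lies in the support of the ergodic component of $x$. Moreover, almost every point of $W$ is regular, and its tangent is $E^u$ and is exponentially expanded. In particular, the length of $f^nW$ tends to infinity.

We first show that the orbit of $x$ leaves $\cN$ infinitely often. Otherwise the support of its ergodic component lies in $\cN$. Each $f^nW$ then lies in a single disc of $\cN$. The recurrent orbit of $x$ must go around one of the two cycles of forty sites. We may assume that it is the forward cycle, since otherwise we can use the inverse map and a stable curve. All points of $W$ take the same times to travel from site to site.

Consider a time when $f^nW$ lies in the disc around $z_1$ or $z_{21}$. By Section~\ref{s:cones}, $E^u$ is in the standard cone at every regular point of this disc, with one possible exception. By \eqref{eq:P1} and Steps 3 and 4 of Lemma~\ref{lem:level}, the exception is a point which has just passed through an entire level with all passages weak. Its last travel time then exceeds each of the previous twenty by a factor of at least $1+\mu/2$.

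If $f^nW$ contained such a point at every late visit, the travel times of $x$ would tend to infinity, contradicting recurrence. So, for arbitrarily large $n$, the curve $f^nW$ is tangent to the standard cone and lies in a small disc. This bounds its length, which is a contradiction.

Now choose a large $n$ with $f^nx\notin\cN$. The curve $f^nW$ contains an arc of length $l_0$ starting at $f^nx$. This arc avoids the interior of $\cN'$, which contains all excursions, so it is tangent to the standard cone. By Subsection~\ref{ss:sites}, it crosses $\Sigma$ transversally. The segment $\Sigma$ is forward invariant and avoids all modifications, so it lies in the stable manifold of $p$ for $f$. The same argument for $f^{-1}$ completes the proof of Proposition~\ref{prop:blocks}.\qed

\end{document}
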